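# Eigenstate thermalization and the Berry conjecture for many-body Hamiltonians with polynomially many random couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove eigenstate thermalization, joint Gaussian fluctuations of eigenvector overlaps, and Wigner–Dyson statistics for Gaussian sums of Pauli strings on $n$ qubits. Polynomially many terms suffice, although the matrix has dimension $2^n$. The result also covers spin Hamiltonians and the Sachdev–Ye–Kitaev model, in the unitary symmetry class, with interaction order at least $C\sqrt{n\log n}$.

## 1. Introduction

Random matrices entered physics as Wigner's substitute for the Hamiltonian of a heavy nucleus. The substitution is drastic. A system of $n$ interacting qubits has $N=2^n$ energy levels and typically only polynomially many coupling constants, whereas a Wigner matrix contains about $N^2$ independent variables. The conjectures of quantum chaos assert that this difference is invisible on the scale of the level spacing.

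There are three main predictions. The eigenvalues $\lambda_\alpha$ should have *Wigner–Dyson statistics* [BGS84]. The *Eigenstate Thermalization Hypothesis* (ETH) [Deu91, Sre94] says that the overlap $\langle u_\alpha,Au_\beta\rangle$ of two eigenvectors with an observable is $\delta_{\alpha\beta}$ times a regular function of the energy, up to an error of order $N^{-1/2}$. *Berry's conjecture* [Ber77], in its many-body form [Sre94], says that these errors and the eigenvector entries are Gaussian.

For Wigner matrices all three are theorems. Gaussianity of the entries is due to Bourgade and Yau [BY17], and ETH and the normality of a diagonal overlap to Cipolloni, Erdős and Schröder [CES21, CES22]. Benigni and Cipolloni [BC24] proved the joint normality of overlaps, and pointed out that universality remained unproved for interacting systems. Recent advances concern growing numbers of entries [BL26] and random regular graphs [HHW26]. All these models have at least as many random variables as eigenvalues.

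Much less is known for many-body ensembles. The global density of spin glasses and of the Sachdev–Ye–Kitaev (SYK) model is semicircular when the interaction order is much larger than $\sqrt n$, and is not semicircular at or below that order [ES14, FTW19]. The SYK spectral edge was found in [He26a, BKM26]. A local law and delocalization bounds for SYK appear in [BC26]; see also [He26b]. Sums of polynomially many random Pauli strings were compared with the GUE at inverse polynomial resolution in [CDBBT24]. The level spacing is exponentially smaller than that resolution. Even at the physical level of rigor, the local statistics of $k$-body ensembles have been disputed [BRW01].

In this article we prove the three predictions for a class of Hamiltonians $H=\sum_P\sqrt{\mu(P)}\,g_PP$ containing sums of $n^C$ random Pauli strings. Unlike in the Wigner case, the overlaps are not those of a Haar basis. Near the energy $E$, the off-diagonal overlaps of a Pauli string $P$ are asymptotically Gaussian with variance
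$$
\frac1N\cdot\frac{1+s}{(1-s)\big((1+s)^2-sE^2\big)},\tag{1.1}
$$
where $s$ is the average commutation sign of $P$ with the terms of $H$. Formula (1.1) agrees with the macroscopic two-point function computed by chord diagrams in [BINT19]. We show that it governs individual eigenvectors.

The usual three-step strategy cannot be started here, because $H$ has no GUE component. We instead reveal the couplings in about $n/\log n$ steps, each of which shrinks a spectral window by a factor $K=n^{O(1)}$. Within a step we use the characteristic flow, as in [vSW19, YY25]. We show that the terms of $H$, compressed to the current window, remain almost free and continue to form a quantum expander.

That small crossing terms imply freeness is the idea behind [BBvH23], and creation operators are used for matrix concentration in [BKNPW26]. Estimates of this kind lose a power of $K$, so they cannot be iterated. The main new ingredient, Lemma 3.5, shows that the errors contract when the window shrinks. Once the window contains only $n^{O(1)}$ levels, the remaining noise is indistinguishable from a GUE matrix, and a comparison argument (Appendix A) completes the proof.

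## 2. Main results

Let $N=2^n$ and $\langle\cdot\rangle=N^{-1}\operatorname{Tr}$. Let $\mu$ be a probability measure on the Pauli strings $P\in\{\mathbb 1,\sigma^x,\sigma^y,\sigma^z\}^{\otimes n}$. We consider
$$
H=\sum_P\sqrt{\mu(P)}\,g_P\,P,\tag{2.1}
$$
with independent standard real Gaussians $g_P$. Define real numbers $s(P),\tilde s(P)$ by
$$
\sum_{P'}\mu(P')P'PP'=s(P)P,\qquad \sum_{P'}\mu(P')P'PP'^{T}=\tilde s(P)P .
$$

**Assumption 2.1.** We have $\mu(\mathbb 1)=0$, and the following hold with a sufficiently large absolute constant $a$.

1. $|s(P)|\le1-1/n$ for $P\ne\mathbb 1$, and $|\tilde s(P)|\le1-1/n$ for all $P$.
2. The set $\mathcal L=\{P:\max(|s(P)|,|\tilde s(P)|)>n^{-a}\}$ satisfies $|\mathcal L|\max_P\mu(P)^{1/2}\le n^{-a}$.

The first condition excludes unitary and antiunitary symmetries. The second says that most strings commute with about half of the terms.

Let $\lambda_\alpha,u_\alpha$ be the eigenvalues and orthonormal eigenvectors of $H$, the latter multiplied by independent uniform phases. Write $G(z)=(H-z)^{-1}$. Let $\rho_{sc}$ be the semicircle density and $m$ its Stieltjes transform. An event has *very high probability* if its complement has probability $O(N^{-D})$ for every $D$. Fix a compact interval $I\subset(-2,2)$ of positive length.

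**Theorem 2.2 (Local law and ETH).** There is an absolute constant $b$ with the following property. Under Assumption 2.1, for any deterministic unit vector $x$ and Hermitian matrix $A$, with very high probability
$$
|\langle x,G(z)x\rangle-m(z)|\le1/n\qquad(\operatorname{Re}z\in I,\ \operatorname{Im}z\ge n^b/N).
$$
Moreover, simultaneously for all $\alpha\ne\beta$ with $\lambda_\alpha,\lambda_\beta\in I$,
$$
|\langle u_\alpha,Au_\beta\rangle|+|\langle u_\alpha,Au_\alpha\rangle-\langle u_\beta,Au_\beta\rangle|\le n^b\langle A^2\rangle^{1/2}\Big(\frac1N+|\lambda_\alpha-\lambda_\beta|\Big)^{1/2},\tag{2.2}
$$
and $|\langle u_\alpha,Au_\alpha\rangle-\langle A\rangle|\le\langle A^2\rangle^{1/2}/n$.

In particular $|\langle x,u_\alpha\rangle|^2\le 2n^b/N$. By a union bound, (2.2) holds for all $4^n$ Pauli observables at once.

For traceless Hermitian $A,A'$ set
$$
v_E(A,A')=\sum_{P\ne\mathbb 1}\langle AP\rangle\langle A'P\rangle\,\frac{1+s(P)}{(1-s(P))\big((1+s(P))^2-s(P)E^2\big)} .
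$$
Fix $p\in\mathbb N$, and let $u_{(1)},\dots,u_{(p)}$ correspond to the first $p$ eigenvalues to the right of $E$. Let $\psi_i=\sqrt N\langle x,u_{(i)}\rangle$, and let $\mathcal O(A)$ be the traceless part of the $p\times p$ matrix
$$
\sqrt{N/v_E(A,A)}\ \big(\langle u_{(i)},Au_{(j)}\rangle\big)_{i,j\le p}.
$$
Taking the traceless part removes the microcanonical average.

**Theorem 2.3 (Berry conjecture and level statistics).** Suppose that Assumption 2.1 holds. Let $x$ be a deterministic unit vector. Let $A_1,\dots,A_l$ be a fixed number of deterministic traceless Hermitian matrices with $0<\|A_j\|\le n\langle A_j^2\rangle^{1/2}$. Let $E$ be uniform on $I$ and independent of $H$. Then the joint law of
$$
E,\qquad\sum_\alpha\delta_{N\rho_{sc}(E)(\lambda_\alpha-E)},\qquad\psi,\qquad(\mathcal O(A_1),\dots,\mathcal O(A_l))
$$
is at Lévy–Prokhorov distance $o(1)$ from the following law. Given $E$, the last three objects are independent. They are the GUE sine process, a standard complex Gaussian vector, and the traceless parts of centered jointly Gaussian Hermitian matrices $\mathcal G(A_j)$ with
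$$
\mathbb E\,\mathcal G(A)_{ij}\,\mathcal G(A')_{i'j'}=\delta_{ij'}\delta_{ji'}\frac{v_E(A,A')}{\sqrt{v_E(A,A)\,v_E(A',A')}} .
$$

Thus (2.2) is optimal for neighboring levels, up to a power of $\log N$.

**Remark 2.4 (Special cases).** Appendix B verifies Assumption 2.1 for the following models, where $C$ is an absolute constant.

(i) *Sparse Hamiltonians:* $H=M^{-1/2}\sum_{i\le M}g_iP_i$, with $M\ge n^C$ independent uniform non-identity strings.

(ii) *$k$-local Hamiltonians:* $\mu$ is uniform on the non-identity strings acting on at most $k$ qubits, where $C\sqrt{n\log n}\le k\le n$.

(iii) *The SYK model* with $2n+2$ Majorana fermions, $n$ even, restricted to a parity sector. The interaction order $q$ is even and $\min(q,2n+2-q)\ge C\sqrt{n\log n}$.

Cases (ii) and (iii) cover the whole semicircular regime up to the factor $\sqrt{\log n}$. We do not treat bounded interaction order, non-Gaussian couplings, the other symmetry classes, or a fixed energy in Theorem 2.3.

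## 3. Scale-by-scale Relaxation

Throughout, $K=n^{k_0}$ for a large absolute constant $k_0$. Exponents $C$ are absolute and do not depend on $k_0$. Thus $n^C$ is much smaller than $K^{1/10}$, while $K^C$ is a large loss. Constants in $\lesssim$ may depend on the energy interval.

Random estimates hold with very high probability. We use Gaussian concentration, the bound $\|H\|\le n$ for (2.1) [Tro12], and the fact that a continuous Hilbert-space martingale with quadratic variation at most $v^2$ stays within $nv$ of its starting point [KS91].

Our quantities are $N^C$-Lipschitz in the energy, the spectral parameters and the couplings, and resolvents are negligible for $|z|\ge N^{C}$. Estimates are therefore uniform in energy, spectral parameters and time by a union bound over a grid. We omit the resulting errors $O(N^{-10})$.

### 3.1. Control parameters

Fix a compact interval $I_0\subset(-2,2)$ with $I$ in its interior. It will shrink by $o(1)$ in total, and we keep its name. Choose $L$ with $\operatorname{Im}m(z)\ge4/L$ for $\operatorname{Re}z\in I_0$ and $0\le\operatorname{Im}z\le1$.

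In Subsections 3.1–3.3, $\mu$ is any probability measure, with weights $\mu_i$ on strings $P_i$. The Hermitian matrix $H$ is *deterministic*, $\|H\|\le N$, and $m_H=\langle G\rangle$. We assume, for some $N^{-1}\le\eta\le n^{-10}$ and all $x$ in a fixed orthonormal basis, that
$$
|\langle x,G(z)x\rangle-m(z)|\le e\le1/n\qquad(\operatorname{Re}z\in I_0,\ \operatorname{Im}z\ge\eta).\tag{3.1}
$$

Given an energy $E$ and a density matrix $\varrho$, put $A^\varrho=A-\operatorname{Tr}\varrho A$ and
$$
d=N\eta,\quad\Lambda=|H-E-i\eta|^{-1/2},\quad W=\eta\Lambda^2,\quad Q(z)=\Lambda^{-1}G(z)\Lambda^{-1},
$$
$$
\hat A=\sqrt\eta\,\Lambda A^\varrho\Lambda,\qquad B_i=\sqrt{\mu_i}\,\hat P_i .
$$
Here $W$ is a soft projection onto the $d$ levels nearest to $E$. Write $\operatorname{tr}=d^{-1}\operatorname{Tr}$ and $\|Y\|_2^2=\operatorname{tr}Y^*Y$, and call this Hilbert space $L^2$. The unnormalized Frobenius and trace norms are $\|\cdot\|_F$ and $\|\cdot\|_1$.

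Let $\Omega=\{z:|\operatorname{Re}z-E|\le3L\eta,\ |\operatorname{Im}z|\ge\eta\}$. By (3.1) and functional calculus, for $z\in\Omega$,
$$
\|W\|\le1,\quad\|W\|_2\asymp1,\quad\operatorname{tr}W\lesssim n,\quad\|Q(z)\|\lesssim1,\quad\mathbb 1\lesssim\sum_{j=0}^{3n}\operatorname{Im}Q(E+i2^j\eta).\tag{3.2}
$$

The uniform measure on all strings gives the GUE. With $w_P=\mu(P)-N^{-2}$, define
$$
\Phi(Y)=\sum_iB_iYB_i,\qquad\tilde\Phi(Y)=\sum_iB_iYB_i^T,\qquad T(Y)=[B_jYB_i]_{i,j},
$$
$$
\Phi_0(Y)=\sum_Pw_P\hat PY\hat P,\qquad\Theta_0(Y)=\sum_Pw_P\operatorname{tr}(Y\hat P)\hat P,\qquad\mathcal V=\sum_Pw_P\hat P\otimes\hat P .
$$
In the block matrix $T(Y)$ the row index is $i$. We identify a map $Y\mapsto AYB$ on $L^2$ with $A\otimes B^T$. Then $\|\Phi_0\|_F=\|\mathcal V\|_F=d\|\Theta_0\|_F$.

Put $\Phi_W(Y)=W\operatorname{tr}(WY)$ and $\varrho_W=W^{1/2}\varrho W^{1/2}$. Orthogonality of the Pauli strings gives
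$$
\Phi(Y)=\Phi_W(Y)+\Phi_0(Y)+d^{-1}\big(\operatorname{Tr}\varrho^2\,WYW-\varrho_WYW-WY\varrho_W\big).\tag{3.3}
$$
The last term is $O(\|Y\|/d)$ in both $\|\cdot\|$ and $\|\cdot\|_2$, and is $O(1/d)$ as a map on $L^2$. Also $\|\Phi-\Phi_0\|_F\lesssim1$.

**Definition 3.1.** Write $Q_j=Q(z_j)$, and take all suprema over $z_j\in\Omega$. For an absolute constant $C_1$ chosen below, set
$$
\begin{aligned}
\theta&=\sup\big(\|\Phi(Q_1)-m_H(z_1)W\|+\|T(Q_1)\|\big),\\
\kappa&=\sup\ \inf_{\xi\in\mathbb C}\big(|\xi|+n\|\Phi_0(Q_1)-\xi W\|_2\big),\\
\chi&=\|\tilde\Phi\|+\inf\big\{|\xi|+n\|\mathcal A_1\|_1+K^{C_1}\|\mathcal A_2\|:\ \Phi_0=\xi\Phi_W+\mathcal A_1+\mathcal A_2\big\},
\end{aligned}
$$
where the last decomposition is Hermitian. For Hermitian $A$ set
$$
F_A=\operatorname{tr}(Q_1\hat AQ_2\hat A),\quad\sigma(A)=\sup|\operatorname{tr}(Q_1WQ_2\hat A)|,\quad q(A)^2=\sup|F_A|+n\sigma(A)^2 .
$$
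Finally set
$$
F_{\mathcal V}=\operatorname{Tr}[(Q_1\otimes Q_3)\mathcal V(Q_2\otimes Q_4)\mathcal V],\qquad\sigma(\mathcal V)=\sup\|\Theta_0(Q_1WQ_2)\|_2,
$$
$$
h^2=\sup|F_{\mathcal V}|+K^{C_1}d^2\sigma(\mathcal V)^2,\qquad\gamma^2=(1+h)/d .
$$

The parameter $\theta$ measures the failure of freeness, $\kappa$ the error in the self-energy, and $\chi$ the failure of expansion. The parameter $h$ measures the distance of the covariance from that of the GUE. The weights are chosen so that no constant factor is lost in a step. Note that $F_A=\langle G(z_1)A^\varrho G(z_2)A^\varrho\rangle$.

The last inequality in (3.2) gives
$$
\|\hat A\|_2\lesssim nq(A)\lesssim n^2\|\hat A\|_2,\qquad\|\mathcal V\|_F\lesssim n^2h.
$$
Suppose that $\theta\le1$ and $q(P)\le n$ for all $P$. Let $\Gamma=[\operatorname{tr}B_iB_j]$, so that $\|\Gamma\|_F=\|\Phi\|_F/d$. Then
$$
\|\Phi(\mathbb 1)\|\lesssim n,\quad\sum_i\|B_i\|_2^2\le n^C,\quad\|\Gamma\|\lesssim n^2\gamma^2,\quad\sum_i|\operatorname{Tr}B_iY|^2\lesssim(\chi+d^{-1})\|Y\|_1^2.\tag{3.4}
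$$
For the last bound it suffices to take $Y=xy^*$ and apply (3.3) to $\operatorname{Tr}(yy^*\Phi(xx^*))$.

**Proposition 3.2.** Assume (3.1). Suppose that each $E\in I_0$ has a state $\varrho$ for which the parameters are bounded by $\theta,\kappa,\chi,h$, and $q(P)\le n$ for all $P$. Suppose also that
$$
\varepsilon^2:=\theta+\kappa+\chi+\gamma\le K^{-C_2}
$$
for a large absolute constant $C_2$. Let $X$ have the law (2.1).

Then, after shrinking $I_0$ by $n^2\sqrt\eta$, each energy has a state $\varrho'$ for which the parameters of $H+\sqrt{L\eta}\,X$ on the scale $\eta'=\eta/K$ satisfy
$$
\begin{gathered}
e'\le e+K^C\varepsilon+n^2\sqrt\eta,\qquad\theta'\le\theta/2+K^C(\kappa+\chi+\gamma)^{1/2},\qquad\chi'\le\chi+K^C\gamma,\\
\kappa'\le\kappa+K^C\min(\chi+\gamma,\varepsilon h),\qquad h'\le(1+n^{-2})h/K+K^C\kappa .
\end{gathered}\tag{3.5}
$$
For each deterministic Hermitian $A$, with right sides maximized over the energy,
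$$
q'\le(1+n^{-2})q,\qquad\sigma'\le\sigma/2+K^C\varepsilon q,\qquad\|\hat A'\|\le\|\hat A\|/2+K^Cq.\tag{3.6}
$$
Moreover, each new energy comes from an old one for which
$$
|\operatorname{Tr}(\varrho'-\varrho)A|\lesssim\sqrt\eta\,\sigma,\qquad F'_A(z_1,z_2)=F_A(\omega_1,\omega_2)+O(\sigma^2+K^C\varepsilon q^2).\tag{3.7}
$$
Here $\omega_j\in\Omega$ lies in the same half-plane as $z_j$, and $|\omega_j-z_j|\le n^2\sqrt\eta$.

We now set up the proof. Fix $E$. Cauchy's estimate and (3.1) give $\eta|m_H'|=o(1)$ at heights at least $2\eta$. For $|\operatorname{Re}z-E|\le4L\eta'$ and $\operatorname{Im}z\ge0$, the contraction principle therefore gives a unique solution of
$$
\omega(z)=z+L\eta\,m_H(\omega(z))
$$
within distance $\eta$ of $z+L\eta m(z)$. It lies in $\Omega$ and has height at least $3\eta$. We extend it to the lower half-plane by conjugation.

Put $z_t=\omega-t\eta m_H(\omega)$ for $t\in[0,L]$. Then $z_L=z$ and $|\operatorname{Im}z_t|\ge|\operatorname{Im}z|$. Within each half-plane the maps $z\mapsto z_t$ are uniformly bi-Lipschitz.

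Let $\omega_0=\omega(E+i0)$, and let $\varrho_0$ be the state proportional to $\operatorname{Im}G(\omega_0)$.

**Lemma 3.3.** Replacing $\varrho$ by $\varrho_0$ has the following effects.

- It changes $\theta,\chi$ by at most $K^C\gamma$, and $\kappa$ by at most $K^Ch/d$.
- It multiplies $\sigma(A),\sigma(\mathcal V),\|\hat A\|_2,\|\mathcal V\|_F$ by at most a constant.
- It changes $\operatorname{Tr}\varrho A$ by $O(\sqrt\eta\,\sigma(A))$, $\|\hat A\|$ by $O(\sigma(A))$, and $F_A$ by $O(\sigma(A)^2)$.
- It changes $F_{\mathcal V}$ by $O(n^Ch^2/K+Kd^2\sigma(\mathcal V)^2)$.

*Proof.* Let $U=\operatorname{Im}Q(\omega_0)/\operatorname{Im}m_H(\omega_0)$. This is a bounded multiple of $Q(\omega_0)WQ(\bar\omega_0)$. The replacement acts by $\hat A\mapsto\hat A-W\operatorname{tr}(U\hat A)$, which gives the statements about $A$.

It sends $B_i$ to $B_i-\alpha_iW$, with $\sum\alpha_i^2\lesssim\|\Gamma\|$. By Cauchy–Schwarz and (3.4), the changes in $\Phi,\tilde\Phi,\Phi(Q)$ and $T(Q)$ have norm at most $n^C\gamma$. Together with (3.3), this handles $\theta$ and $\chi$.

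Put $Z=\Theta_0(U)$, so that $\|Z\|_2\lesssim\sigma(\mathcal V)\le h/d$. The tensor $\mathcal V$ changes by
$$
-W\otimes Z-Z\otimes W+\operatorname{tr}(UZ)\,W\otimes W,
$$
whose Frobenius norm is $O(d\sigma(\mathcal V))$. This formula gives the remaining claims, using Young's inequality for $F_{\mathcal V}$. ∎

From now on $\varrho=\varrho_0$ and $|\operatorname{Im}z|\ge\eta'/2$. Take independent Brownian motions $b_i$ and set
$$
H_t=H+\sqrt\eta\sum_ib_i(t)\sqrt{\mu_i}P_i^\varrho,\qquad Q_0=Q(\omega),
$$
$$
Q_t=\Lambda^{-1}(H_t-z_t)^{-1}\Lambda^{-1}=\Big(Q_0^{-1}+\sum_ib_i(t)B_i+tm_H(\omega)W\Big)^{-1},
$$
$$
\Delta_t=\Phi(Q_t)-m_H(\omega)W.
$$
Primes refer to $(H_L,E,\eta',\varrho_0)$. With $R=\Lambda'\Lambda^{-1}$ we have $\operatorname{tr}'=K\operatorname{tr}$ and
$$
\begin{gathered}
\hat A'=K^{-1/2}R\hat AR^*,\qquad W'=K^{-1}RWR^*,\qquad R^*Q'(z)R=Q_L(z),\\
R^*R\lesssim\mathcal Y:=\sum_{j\le3n}\operatorname{Im}Q_L(E+i2^j\eta').
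\end{gathered}\tag{3.8}
$$

### 3.2. Factorization of the resolvent

**Lemma 3.4.** We have $\|Q_t\|\le K^C$ and $\|\Delta_t\|+\|T(Q_t)\|\le K^C\theta$.

The proof uses only (3.1) and the smallness of $\theta$. It applies to any $t\le2L$ and any $\omega\in\Omega$ in the upper half-plane with $\operatorname{Im}z_t\ge\eta/(2K)$.

*Proof.* Fix $t$ and write $b_i(t)=\sqrt t\,g_i$. Let random matrices act by multiplication on vector-valued polynomials in $g$, equipped with the Gaussian $L^2$ norm. Since $g_i=\partial_i+\partial_i^*$,
$$
\sum_ib_iB_i=X_++X_-,\qquad X_+=\sqrt t\sum_iB_i\partial_i^*,\quad X_-=X_+^* .
$$
Let $D\in\{n^5,Kn^5\}$. All operator estimates below hold on polynomials of degree $O(D)$, and so they pass to adjoints.

On such polynomials the column $(\partial_i)$ and the row $(\partial_i^*)$ have norm $O(\sqrt D)$. Using also $\partial_j\partial_i^*=\delta_{ij}+\partial_i^*\partial_j$, we get for deterministic $Y$
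$$
X_-YX_+=t\Phi(Y)+O(D\|T(Y)\|),\qquad X_-YX_+\lesssim D\,\Phi(Y)\ \text{ if }Y\ge0.\tag{3.9}
$$

*Powers of $Q_0X_\pm$.* Take $\operatorname{Im}\omega>0$. We have
$$
Q_0^*WQ_0=\frac{\eta\operatorname{Im}Q_0}{\operatorname{Im}\omega},\qquad \frac{t\eta\operatorname{Im}m_H(\omega)}{\operatorname{Im}\omega}=1-\frac{\operatorname{Im}z_t}{\operatorname{Im}\omega}\le1-\frac{c'}K.
$$
Let $W_1=W+K^{-2}$. Bound $Q_0^*Q_0$ by the dyadic sum in (3.2) and apply the first formula of (3.9). This gives
$$
(Q_0X_+)^*W_1(Q_0X_+)\le\Big(1-\frac{c'}{2K}\Big)W_1,\qquad X_-X_+\lesssim nW_1 .
$$
The same holds with $Q_0^*$. Iterating and taking adjoints, we obtain for some $c>0$
$$
\|(Q_0X_\pm)^j\|\le n^Ce^{-4cj/K}.\tag{3.10}
$$

*A norm on power series.* Consider formal series $Z=\sum_j\zeta^jZ_j$ in which $Z_j$ changes the degree by at most $j$. Let $\|\cdot\|_{(r)}$ be the operator norm on polynomials of degree at most $r$. The seminorm
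$$
|\!|\!|Z|\!|\!|=\sum_{j\le D}e^{cj/K}\|Z_j\|_{(D-j)}
$$
is submultiplicative.

Suppose each $Z_j$ is multiplication by a polynomial matrix of dimension at most $N^C$. For $j\le D/n^3$, apply $(Z_j^*Z_j)^{n^2}$ to the constant basis vectors. This gives
$$
\mathbb E\operatorname{Tr}(Z_j^*Z_j)^{2n^2}\le N^C\|Z_j\|_{(D-j)}^{4n^2}.
$$
By Markov's inequality, with very high probability
$$
\sum_{j\le D/n^3}e^{cj/K}\|Z_j(g)\|\le2|\!|\!|Z|\!|\!|.\tag{3.11}
$$
Now let $D=Kn^5$, and let $Z$ be the formal inverse of a polynomial in $\zeta$ of bounded degree, with $|\!|\!|Z|\!|\!|\le K^C$. Its truncation at order $Kn^2$ inverts that polynomial at $\zeta=1$, up to an error $e^{-cn^2/2}$. Thus (3.11) also bounds the actual inverse at $\zeta=1$, its linear images, and products of these.

*The factorization.* Define the series $\mathbf Q$ by
$$
Q_0\mathbf Q^{-1}=1+\zeta Q_0(X_++X_-)+\zeta^2tm_H(\omega)Q_0W .
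$$
It corresponds to $Q_t$ at $\zeta=1$. Put
$$
\mathsf E_\pm=(1+\zeta Q_0X_\pm)^{-1},\qquad\mathcal P=X_-Q_0X_+-tm_H(\omega)W.
$$
Then
$$
Q_0\mathbf Q^{-1}=\mathsf E_-^{-1}\mathsf E_+^{-1}-\zeta^2Q_0\mathcal P.\tag{3.12}
$$
By (3.9) and (3.10), $\|\mathcal P\|\lesssim D\theta$ and $|\!|\!|\mathsf E_\pm|\!|\!|\le D^C$. With $\tilde Q=\mathsf E_+\mathsf E_-Q_0$, the Neumann series gives
$$
\mathbf Q=\tilde Q+\zeta^2\tilde Q\mathcal P\tilde Q+O(D^C\theta^2).
$$

Let $\mathbf B=\sum_iB_i\otimes e_i$, so that $\Phi(Y)=\mathbf B^*Y\mathbf B$. The block matrix $T(Y)$ is the same product, with $\mathbf B^*$ acting on a different copy of the auxiliary space. Both $\mathbf B^*Q_0X_+$ and $X_-Q_0\mathbf B$ have norm $O(\sqrt D\,\theta)$.

Let $Z$ be $\Phi(\mathbf Q)-m_H(\omega)W$ or $T(\mathbf Q)$, with constant term $Z_0$. Then
$$
\begin{aligned}
Z=Z_0&+\mathbf B^*(\mathsf E_+-1)Q_0\mathbf B+\mathbf B^*(\mathsf E_--1)Q_0\mathbf B\\
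&+\zeta^2\mathbf B^*\mathsf E_-Q_0\mathcal P\mathsf E_+Q_0\mathbf B+O(D^C\theta^2).
\end{aligned}\tag{3.13}
$$
Hence $|\!|\!|\mathbf Q|\!|\!|\le D^C$ and $|\!|\!|Z|\!|\!|\le D^C\theta$. The lemma follows from (3.11). ∎

The next lemma replaces the loss $K^C$ by $n^C$. Combined with the negative powers of $K$ in (3.8), this produces a contraction. We write $\operatorname{tr}_1,\operatorname{tr}_2$ for partial traces normalized by $d$.

**Lemma 3.5.** Let $\vartheta=\theta^2+(\kappa+\chi+\gamma)^{1/2}$.

(a) If $Z=\Delta_L$ or $Z=T(Q_L)$, then $\|RZR^*\|\le n^C\theta+K^C\vartheta$.

(b) If $Z$ is deterministic, then $\|RZR^*\|\le n^C\|Z\|+K^C\|Z\|_2$.

(c) Let $\mathcal A$ be a deterministic Hermitian operator on $\mathbb C^N\otimes\mathbb C^N$ with $\operatorname{tr}_1\mathcal A^2\le\beta^2$ and $\operatorname{tr}_2\mathcal A^2\le\beta^2$. Then
$$
\|(R\otimes R)\mathcal A(R\otimes R)^*\|\le n^C\|\mathcal A\|+K^C\beta .
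$$
The same bound holds for $(R\otimes\bar R)\mathcal A(R\otimes\bar R)^*$ after subtracting an operator of trace norm at most $K^C\|\mathcal A\|$.

*Proof.* We keep the preceding notation, with $t=L$ and $D=Kn^5$.

*Step 1: long products mix.* A *chain* is a product
$$
(Q_0X_+)^j(Q_0\mathbf B)^\iota(Q_0^\dagger X_+)^{j'},\qquad\iota\in\{0,1\}.
$$
Here $Q_0^\dagger$ is $Q_0$ at a possibly different spectral parameter, and $\mathbf B$ creates a new auxiliary factor. The length is $j+\iota+j'$. By (3.10), every chain has norm at most $n^C$.

For a deterministic $Y$ on $\mathbb C^N\otimes\mathbb C^r$, put
$$
\|Y\|_{2,\infty}^2=\|\operatorname{tr}_1Y^*Y\|,\qquad\|Y\|_{2,2}^2=\operatorname{Tr}\operatorname{tr}_1Y^*Y .
$$
Expand the first factor in an orthonormal basis of $L^2$. This shows that a map on $L^2$, tensored with the identity, is bounded in either norm by its norm on $L^2$. It also shows that $\|\operatorname{tr}_1(WY)\|\lesssim\|Y\|_{2,\infty}$ and $\|Y\|\le N\|Y\|_{2,\infty}$.

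Let $Y\ge0$ and let $\mathsf c$ be one factor of a chain. By (3.9),
$$
\mathsf c^*Y\mathsf c\lesssim D\,\Phi(Q_0^*YQ_0)\lesssim D\|Y\|_{2,\infty}+D\,\big|(\Phi-\Phi_W)(Q_0^*YQ_0)\big| .
$$
We iterate this on the last term only, and use (3.10) on the scalar terms. Since $\|\Phi-\Phi_W\|\lesssim\chi+\gamma$, a chain $\mathsf C$ of length $j$ satisfies
$$
\mathsf C^*Y\mathsf C\le K^C\|Y\|_{2,\infty}+Y_j.\tag{3.14}
$$
Here $Y_j\ge0$ is deterministic, and in both norms it is at most $(K^C(\chi+\gamma))^j\le2^{-j}$ times the norm of $Y$. In particular, for deterministic $Z$,
$$
\|Z\mathsf C\|^2\le K^C\|Z^*Z\|_{2,\infty}\qquad\text{if }j\ge n.\tag{3.15}
$$
By (3.3) and (3.4), the right side is at most $K^C(\kappa+\gamma)$ for $Z=\Delta_0$, $T(Q_0)$ or $\mathbf B^*$.

Next, let $\mathsf C_1,\mathsf C_2$ be chains of total length at least $2n$, with $\mathsf C_1$ nonempty. We claim that
$$
\Big\|\sum_iB_i\mathsf C_1Q_0B_i\mathsf C_2\Big\|^2\le K^C(\chi+\gamma).\tag{3.16}
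$$
If $\mathsf C_1$ has length at least $n$, use (3.15) with $Z=\mathbf B^*$. Otherwise apply (3.14) to $\mathsf C_1$ and $Y=\mathbf B\mathbf B^*$. This $Y$ has $\|Y\|_{2,\infty}\le n^C\gamma$ and $\|Y\|_{2,2}\le n^C$. Hence $\|\mathbf B^*Q_0^*Y_jQ_0\mathbf B\|_2\le K^C(\chi+\gamma)$, and (3.15) for $\mathsf C_2$ proves the claim.

Finally, if $\mathsf C$ has length at least $2n$, then
$$
\|\mathcal P\mathsf C\|+\|X_-Q_0\mathbf B\,\mathsf C\|\le K^C\vartheta.\tag{3.17}
$$
To see this, move the derivative in $X_-$ to the right. If it hits a factor of $\mathsf C$, use (3.16). If it passes through everything, use (3.15) with $Z=\mathbf B^*$. The only remaining term is $t\Delta_0\mathsf C$, and (3.15) covers it.

For a longer chain we apply these bounds to its first $2n+1$ factors and (3.10) to the rest. They are therefore summable in $|\!|\!|\cdot|\!|\!|$.

*Step 2: proof of (a) and (b).* Split each series into its low part, of order at most $5n$, and its high part. The bounds of Lemma 3.4 with $D=n^5$, together with (3.11), give pointwise
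$$
\|\mathcal Y^{\rm low}\|\le n^C,\qquad\|Z^{\rm low}\|\le n^C\theta.
$$
Every explicit high term in (3.13) contains $\mathbf B^*\mathsf C$ or $\mathcal P\mathsf C$ with a chain of length at least $2n$, or the adjoint of such a product. Thus $\|Z^{\rm high}\|\le K^C\vartheta$.

Now multiply (3.13) on the right by $(\zeta Q_0^\dagger X_+)^j$ with $j\ge2n$. Its first term is bounded by (3.15), its second by (3.15) or (3.16), and its third and fourth by (3.17). The product is $O(K^C\vartheta)$.

Up to $O(K^C\theta)$, each high term of $\mathbf Q$ begins with at least $2n$ factors $Q_0X_+$ or ends with at least $2n$ factors $X_-Q_0$. Since $Z^*$ is $Z$ at the conjugate parameter,
$$
u^2:=\|Z\mathcal Y^{\rm high}Z^*\|+\|Z^*\mathcal Y^{\rm high}Z\|\le K^C\theta\vartheta .
$$
Let $\Pi$ project onto the left or the right singular vectors of $Z$ with singular value above $u$. Then $\|\Pi\mathcal Y^{\rm high}\Pi\|\le1$, so $\|R\Pi\|\le n^C$ by (3.8). Since $\|R\|\le K^C$,
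$$
\|RZR^*\|\le n^C\|Z\|+K^Cu .
$$
Young's inequality gives (a). For deterministic $Z$, (3.15) gives $u^2\le K^C(\|Z\|^{3/2}\|Z\|_2^{1/2}+\theta\|Z\|^2)$, and (b) follows in the same way.

*Step 3: proof of (c).* We treat $R\otimes\bar R$. Superscripts $1,2$ denote the tensor factors, and all matrices in the second factor are transposed. The preceding estimates are invariant under transposition.

Let $\mathcal Q=\mathbf Q^1\otimes\mathbf Q^2$, at any two spectral parameters, and let $\mathcal Q_0$ be its constant term. The operators $X_+^1,X_+^2$ commute, and so do $X_-^1,X_-^2$. Also
$$
[X_-^2,X_+^1]=t\sum_iB_i\otimes B_i^T=t\Phi .
$$
Multiply the two copies of (3.12) and exchange the middle factors. With $\mathcal N=\mathsf E_+^1\mathsf E_+^2\mathsf E_-^1\mathsf E_-^2$ we get
$$
\mathcal Q_0\mathcal Q^{-1}=\mathcal N^{-1}-\zeta^2t\,(\mathsf E_-^1)^{-1}\mathcal Q_0\Phi\,(\mathsf E_+^2)^{-1}+O(K^C\theta).
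$$
Replace $\Phi$ by the rank-one operator $\Phi_W=ww^*$, where $w=W/\sqrt d$. The Gram matrix of the vectors $B_i^1\mathcal Q_0w$ has norm $O(\|\Gamma\|)$, so $\|X_-^1\mathcal Q_0w\|\le K^C\gamma$. Likewise $\|w^*Q_0^2X_+^2\|\le K^C\gamma$. Therefore
$$
\mathcal Q^\flat:=(\mathcal Q^{-1}+\zeta^2t\Phi_W)^{-1}=\mathcal N\mathcal Q_0+O(K^C\varepsilon^2).
$$
The coefficients of $\mathcal Q^\flat$ are multiplication operators. At $\zeta=1$ it differs from $\mathcal Q$ by rank at most one.

Let $\Pi=\mathbf 1(|\mathcal A|>K^{C'}\beta)$ with $C'$ large. Both partial traces of $\Pi$ are at most $K^{-2C'}$. Expand the four geometric series in $\Pi\mathcal N\mathcal Q_0\Pi$. By (3.15), the terms with some exponent at least $n$ sum to $O(1)$. By (3.10), the other $n^4$ terms sum to at most $n^C$. Thus $\|\Pi\mathcal Q^\flat\Pi\|\le n^C$ by (3.11).

Summing over the spectral parameters in $\mathcal Y$, we find that $\Pi(\mathcal Y\otimes\mathcal Y^T)\Pi$ has norm at most $n^C$ up to an operator of rank $O(n^2)$. By (3.8), the same holds for $(R\otimes\bar R)\Pi$. Since $\|R\|\le K^C$, the assertion follows.

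For $R\otimes R$ the commutator is $t\tilde\Phi=O(\chi)$, so no rank-one correction is needed. ∎

### 3.3. Analysis of the flow

*Proof of Proposition 3.2.* Itô's formula gives
$$
dQ_t=-\sum_iQ_tB_iQ_t\,db_i+Q_t\Delta_tQ_t\,dt.\tag{3.18}
$$
We stop all martingales if a bound already established fails.

*Linear quantities.* The resolvent identity and (3.4) give $\|Q_t-Q_0\|_2\le K^C$. Hence $\|\Phi_0(Q_t)\|_2\le K^C\varepsilon^2$. By (3.3),
$$
\Delta_t=\Phi_0(Q_t)+f_tW+O(K^C/d),\qquad f_t=\operatorname{tr}(WQ_t)-m_H(\omega).
$$
Pairing with $W$ and using Lemma 3.4 bounds $f_t$, and gives $\|\Delta_t\|_2\le K^C\varepsilon^2$.

Now (3.18) and (3.4) imply, for every deterministic linear map $\Theta$ from $L^2$ to a Hilbert space and every deterministic vector $y$,
$$
\|\Theta(Q_t-Q_0)\|\le K^C\varepsilon\|\Theta\|_F,\qquad|\langle y,(Q_t-Q_0)y\rangle|\le K^C\varepsilon\|y\|^2.\tag{3.19}
$$
Take $y=\Lambda x$, for which $\|y\|^2\lesssim n$. This proves the bound on $e'$ for $H_L$.

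Write $Q_{j,t}=Q_t(z_j)$ with $z_j\in\Omega'$. We have
$$
Q_{1,t}WQ_{2,t}=\eta\,\frac{Q_{1,t}-Q_{2,t}}{z_{1,t}-z_{2,t}}.\tag{3.20}
$$
Suppose that $\Theta(U)=0$, and let $\sigma_\Theta=\sup_\Omega\|\Theta(Q(z)WQ(z'))\|$. Then
$$
\Theta(Q_{1,t}WQ_{2,t})=\Theta(J)+O(K^C\varepsilon\|\Theta\|_F),\qquad\|\Theta(J)\|\lesssim\sigma_\Theta,\tag{3.21}
$$
where $J=\eta(Q(\omega_1)-Q(\omega_2))/(z_{1,t}-z_{2,t})$ is deterministic. The error comes from (3.19), with Cauchy's estimate when $|z_1-z_2|\le\eta'/4$.

To bound $\Theta(J)$, note that $\omega\mapsto\Theta(Q(\omega))$ has Lipschitz constant $\sigma_\Theta/\eta$ in each half of $\Omega$. This suffices for two points in the same half-plane. For points in opposite half-planes, also use $\Theta(Q(\omega_0))=\Theta(Q(\bar\omega_0))$ and $|z_j-E|\lesssim|\operatorname{Im}z_j|$.

*One observable.* Apply Itô's formula to $\operatorname{tr}(Q_{1,t}\hat AQ_{2,t}\hat A)$. By Lemma 3.4 and the last bound in (3.4), the martingale and the terms containing $\Delta_t$ are $O(K^C\varepsilon q^2)$. The covariation term is
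$$
\operatorname{tr}\big(\Phi(Q_{1,t}\hat AQ_{2,t})\,Q_{2,t}\hat AQ_{1,t}\big)=\operatorname{tr}(Q_{1,t}WQ_{2,t}\hat A)^2+O(K^C\varepsilon q^2).
$$
By (3.21), the square is $O(\sigma^2+K^C\varepsilon q^2)$. The same estimate and (3.8) give
$$
\sigma'\lesssim K^{-1/2}\sigma+K^C\varepsilon q.
$$
The weight $n$ in $q^2$ absorbs all the terms $O(\sigma^2)$, including those from Lemma 3.3. This proves (3.7) and the first two bounds in (3.6). The third is Lemma 3.5(b).

In particular $\|\hat A'\|_2'\le n^C\|\hat A\|_2$, and by linearity this extends to non-Hermitian $A$. Every matrix $Y$ equals $\operatorname{tr}(UY)W+\hat A$ for some $A$. Thus, for deterministic $Y$,
$$
\big\|K^{-1}RYR^*-\operatorname{tr}(UY)W'\big\|_2'\le n^CK^{-1/2}\|Y\|_2.\tag{3.22}
$$

*The parameter $\kappa$.* We have $\Phi_0'(Q')=K^{-1}R\Phi_0(Q_L)R^*$. Using either the operator norm of $\Phi_0$ or (3.19),
$$
\|\Phi_0(Q_t-Q_0)\|_2\le K^C\min(\chi+\gamma,\varepsilon h).\tag{3.23}
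$$
By (3.22), the map $Y\mapsto K^{-1}RYR^*$ does not increase $\inf_\xi(|\xi|+n\|Y-\xi W\|_2)$ for deterministic $Y$. Applying this to $\Phi_0(Q_0)$ proves the bound on $\kappa'$.

*The parameter $h$.* Apply Itô's formula to $F_{\mathcal V}$ with $Q_j$ replaced by $Q_{j,t}$, and omit $t$ from the notation. The martingale and the $\Delta_t$ terms are $O(K^C\varepsilon h^2)$ as before.

There are six covariation terms. The pairs $(1,3)$ and $(2,4)$ contain $\sum B_i\otimes B_i=\tilde\Phi$, so they obey the same bound. Each of the other four contains $\Phi$ acting on two of the four matrix indices of $\mathcal V$. We may replace it by $\Phi_W$ at the same cost. The pairs $(1,2)$ and $(1,4)$ then give
$$
d^2\operatorname{tr}\big(Q_3\,\Theta_0(Q_1WQ_2)\,Q_4\,\Theta_0(Q_1WQ_2)\big),\qquad\operatorname{tr}\big(\Phi_0(Q_4WQ_1)\,Q_2\,\Phi_0(Q_1WQ_4)\,Q_3\big).
$$
The pairs $(3,4)$ and $(3,2)$ have the same forms.

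By (3.21), the first expression is at most $K^Cd^2\sigma(\mathcal V)^2+K^C\varepsilon h^2$. By (3.20), (3.23) and Cauchy's estimate, the second is at most $K^C(\kappa^2+\varepsilon h^2)$. Also, (3.21) and (3.22) give
$$
\sigma'(\mathcal V)\le n^CK^{-1/2}\sigma(\mathcal V)+K^C\varepsilon h/d.
$$
Passing to the new window multiplies both $F_{\mathcal V}$ and $d^2$ by $K^{-2}$. Including the errors from Lemma 3.3,
$$
K^2h'^2\le\sup|F_{\mathcal V}|+(K^C+n^CK^{C_1-1})d^2\sigma(\mathcal V)^2+n^{-2}h^2+K^C\kappa^2 .
$$
The first exponent $C$ comes only from $\|Q_t\|$, so it does not depend on $C_1$. Choosing $C_1$ larger proves the bound on $h'$.

*The parameter $\chi$.* By (3.8), the new operators are
$$
\tilde\Phi'=K^{-1}(R\otimes R)\tilde\Phi(R\otimes R)^*,\qquad\Phi_0'=K^{-1}(R\otimes\bar R)\Phi_0(R\otimes\bar R)^*.
$$
We have $\operatorname{tr}_1\tilde\Phi^2=\sum\Gamma_{ij}B_iB_j\le n^C\gamma^2$. The same holds for the other partial trace, and for $\Phi$. Lemma 3.5(c) gives $\|\tilde\Phi'\|\le\|\tilde\Phi\|+K^C\gamma$.

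Take an optimal decomposition $\Phi_0=\xi\Phi_W+\mathcal A_1+\mathcal A_2$.

- The first term becomes $\xi\Phi_{W'}$.
- Diagonalize $\mathcal A_1$ and apply (3.22) to its eigenvectors. It becomes $O(\|\mathcal A_1\|_1)\Phi_{W'}$ plus an operator of trace norm at most $n^CK^{-1/2}\|\mathcal A_1\|_1$.
- Since $\|\mathcal A_2-\Phi\|_F\lesssim1$, Lemma 3.5(c) applies to $\mathcal A_2$ with $\beta=K^C\gamma$. It becomes an operator of norm at most $n^CK^{-1}\|\mathcal A_2\|+K^C\gamma$, plus one of trace norm at most $K^C\|\mathcal A_2\|$.

The last exponent again comes only from $\|R\|$. For large $C_1$, these estimates give $\chi'\le\chi+K^C\gamma$.

*The parameter $\theta$.* By (3.8),
$$
T'(Q')=K^{-1}RT(Q_L)R^*,\qquad\Phi'(Q')-m_{H_L}(z)W'=K^{-1}R\Delta_LR^*-f_LW' .
$$
The left side of the second identity has $L^2$ norm $O(\kappa'+1/d')$. Pairing with $W'$ gives
$$
|f_L|\lesssim nK^{-1}\|R\Delta_LR^*\|+\kappa'+1/d'.
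$$
Lemma 3.5(a) now yields $\theta'\le n^C\theta/K+K^C\vartheta$, which implies the required bound.

*Removing the centering.* Take $X=L^{-1/2}\sum b_i(L)\sqrt{\mu_i}P_i$. Then
$$
H+\sqrt{L\eta}\,X=H_L+\phi(E),\qquad\phi(E)=\sqrt{L\eta}\operatorname{Tr}\varrho_0(E)X.
$$
The estimates above hold for all $E$ simultaneously. They describe the left side at the energy $E+\phi(E)$. The function $\phi$ is continuous and $O(n\sqrt\eta)$, so these energies cover the shrunken interval. ∎

### 3.4. The initial scale

We return to the random matrix (2.1) under Assumption 2.1.

**Lemma 3.6.** Let $\eta_0=n^{-a_0}$, with $a_0$ large compared with $k_0$, and with $a$ large compared with $a_0$. On the scale $\eta_0$, with $\varrho=\mathbb 1/N$, the parameters $e,\theta,\kappa,\chi,\gamma^2$ are at most $\eta_0^{1/2}$. For traceless Hermitian $A$ with $\langle A^2\rangle=1$, we have $\sigma(A)\le\eta_0$ and
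$$
F_A(z_1,z_2)=\sum_P\frac{\langle AP\rangle^2\,m(z_1)m(z_2)}{1-s(P)m(z_1)m(z_2)}+O(\eta_0).\tag{3.24}
$$

*Proof.* Call a quantity *negligible* if it is $O(\eta_0^{-C}n^{-a/2})$. Run the flow (3.18) for $t\in[0,1]$ with
$$
W=\Lambda=\mathbb 1,\quad B_i=\sqrt{\mu_i}P_i,\quad Q_0=m(z),
$$
and with $m(z)$ in place of $m_H(\omega)$. Then $Q_t=(H_t-z-(1-t)m(z))^{-1}$, where $H_t$ has the law of $\sqrt t\,H$. Also $\Delta_0=0$.

The matrix $T(\mathbb 1)$ is unitarily equivalent to the scalar matrix $[\pm\sqrt{\mu_i\mu_j}]$ of commutation signs, tensored with the identity. Taking the trace of the fourth power of the scalar matrix,
$$
\|T(\mathbb 1)\|^4\le\sum_{i,j}\mu_i\mu_j\,s(P_iP_j)^2\le|\mathcal L|\max\mu+n^{-2a}\le2n^{-2a}.
$$
Since $|m(z)|\le1-c\eta_0$, the proof of Lemma 3.4 applies with $1/\eta_0$ in place of $K$. Hence $\Delta_t$ and $T(Q_t)$ are negligible, and so are the new $\theta$ and $\kappa$.

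Expanding in Pauli strings gives, for unit vectors $x,y$,
$$
\sum_i|\langle y,B_ix\rangle|^2\le n^{-a}+|\mathcal L|/N\le2n^{-a}.
$$
By (3.18), $e$ is negligible. So is $\gamma^2$, because $\|\mathcal V\|_F\le\eta_0^{-1}N(\sum w_P^2)^{1/2}$.

Conjugation by a Pauli string preserves the law of $H_t$. Thus $\langle Q_{1,t}PQ_{2,t}P'\rangle$ has mean zero for $P\ne P'$. By Gaussian concentration,
$$
|\langle Q_{1,t}PQ_{2,t}P'\rangle|\lesssim n\eta_0^{-3}\max\mu^{1/2}\qquad(P\ne P').\tag{3.25}
$$
For $F=\langle Q_{1,t}PQ_{2,t}P\rangle$, the covariation term in Itô's formula is
$$
\sum_{P'}s(P')\langle Q_{1,t}PQ_{2,t}P'\rangle\langle P'Q_{2,t}PQ_{1,t}\rangle .
$$
Use (3.25) on $\mathcal L\setminus\{P\}$ and Parseval's identity outside $\mathcal L\cup\{P\}$. Up to a negligible error,
$$
F(t)=m(z_1)m(z_2)+s(P)\int_0^tF^2 .
$$
For $P\ne\mathbb 1$, the exact solution is bounded by $(1-t|s(P)|)^{-1}\le n$. Gronwall's inequality therefore loses only $O(n^2)$. This proves (3.24) for $A=P$.

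For general $A$, the mean of $F_A$ is the corresponding diagonal sum, and $\langle G(z_1)G(z_2)A\rangle$ has mean zero. Concentration gives (3.24) and the bound on $\sigma(A)$.

It remains to bound $\chi$. Up to a negligible error,
$$
\Phi_0(Y)=\eta_0\sum_{P\ne\mathbb 1}s(P)\,\langle\Lambda P\Lambda Y\rangle\,\Lambda P\Lambda ,
$$
where $\Lambda$ now refers to the scale $\eta_0$. The strings outside $\mathcal L$ contribute at most $n^{-a}/\eta_0$ to the norm. The others contribute at most $\eta_0$ times the norm of the Gram matrix $[\langle\Lambda^2P\Lambda^2P'\rangle]$, indexed by $\mathcal L\setminus\{\mathbb 1\}$.

By (3.2), this Gram matrix is dominated by a sum of $O(n^2)$ matrices $[\langle\operatorname{Im}G(z_1)P\operatorname{Im}G(z_2)P'\rangle]$. Each has norm $O(n)$ by (3.24), (3.25) and Assumption 2.1. Hence $\|\Phi_0\|\le n^C\eta_0$.

Transposing the second resolvent replaces $s$ by $\tilde s$ throughout, with $P=\mathbb 1$ now allowed. This gives $\|\tilde\Phi\|\le n^C\eta_0$. Thus $\chi\le K^C\eta_0\le\eta_0^{1/2}$. ∎

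### 3.5. Iteration

Put $\delta=\eta_0^{1/2}$ and $\eta_j=\eta_0K^{-j}$. Starting from Lemma 3.6, apply Proposition 3.2 repeatedly with independent copies of $X$. There are fewer than $n$ steps. As long as $\varepsilon^2\le K^{-C_2}$, the recursions (3.5) give successively
$$
h\le2\delta d+K^C\max\kappa,\qquad\gamma^2\lesssim\delta+1/d,
$$
$$
\chi+\kappa\le K^C(\delta+1/d)^{1/2},\qquad\theta\le K^C(\delta+1/d)^{1/4},
$$
where the maximum is over the earlier steps.

The iteration therefore continues to a final scale $\eta_*$ with $K^{C_3}\le d_*:=N\eta_*\le K^{C_3+1}$, for any sufficiently large $C_3$ and $a_0$. We choose them so that all accumulated errors are at most $n^{-10}$. Note that the main term of (3.24) is $O(n^2)$-Lipschitz in each variable.

For traceless $A$ with $\langle A^2\rangle=1$, (3.6) and (3.7) then give, at every stage,
$$
q(A)\le n,\qquad e+\sigma(A)+|\operatorname{Tr}\varrho A|\lesssim n^{-10},\tag{3.26}
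$$
and (3.24) holds with error $O(n^{-10})$. If $\|A\|\le n$, we also have $\|\hat A\|\le K^C$ after $O(\log n)$ steps.

At the first stage with $d\le\delta^{-1/2}$ we have $h+\kappa\le K^C\delta^{1/4}$. By (3.5), for a suitable $C'$, the quantity $h+K^{C'}\kappa$ grows by at most a factor $1+1/K$ per step. Hence
$$
h+\kappa\le K^C\delta^{1/4}\qquad\text{whenever }d_*\le d\le\delta^{-1/2}.\tag{3.27}
$$

The final matrix has the law of $H$ multiplied by a deterministic factor $1+O(\eta_0)$. This dilation does not affect our conclusions.

*Proof of Theorem 2.2.* Include $x$ in the basis used in (3.1). The local law then follows from (3.26). We may assume that $A$ is traceless and $\langle A^2\rangle=1$.

Let $a(E)=\operatorname{Tr}\varrho A$ at the final stage, and write $A_{\alpha\beta}=\langle u_\alpha,Au_\beta\rangle$. The domain $\Omega$ contains all heights above $\eta_*$. The dyadic bound in (3.2) therefore gives, for every $y\ge\eta_*$,
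$$
\frac1N\sum_{\alpha,\beta}\frac{|A_{\alpha\beta}-a(E)\delta_{\alpha\beta}|^2}{|\lambda_\alpha-E-iy|\,|\lambda_\beta-E-iy|}\lesssim n^2q(A)^2.\tag{3.28}
$$
Take $E=\lambda_\alpha$ and $y=\eta_*$. This proves the off-diagonal bound and shows that $|A_{\alpha\alpha}-a(\lambda_\alpha)|\le n^Cd_*/\sqrt N$. With (3.26), it also proves the last assertion of the theorem.

Next take $y=\eta_*+|\lambda_\alpha-\lambda_\beta|$. By the local law, at least $cNy$ eigenvalues lie within distance $Cy$ of both $\lambda_\alpha$ and $\lambda_\beta$. Keep their diagonal terms in (3.28), once with $E=\lambda_\alpha$ and once with $E=\lambda_\beta$. We obtain $|a(\lambda_\alpha)-a(\lambda_\beta)|\le n^C\sqrt y$, which completes (2.2). ∎

### 3.6. The last scales

Choose a stage with $d_*^{C_4}\le d\le Kd_*^{C_4}$, where $C_4$ is large. Condition on the matrix $H_\circ$ at this stage. The final matrix is $H_\circ+\sqrt\tau X$, where $\tau\in[L\eta,2L\eta]$ is the sum of the remaining variances.

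By (3.27), increasing $a_0$ makes $h+\kappa$ smaller than any prescribed power of $1/d$. Appendix A will use this to replace $X$ by a GUE matrix $V$. We first analyze the resulting model.

Let $B^G_P=\hat P/N$ be the matrices $B_i$ for the uniform measure. Let $(B_i)$ be either this family or the original one. Then
$$
\big\|[B_P^GQ(z)B_i]_{i,P}\big\|\le K^C\gamma.\tag{3.29}
$$
Indeed, without centering, a unitary change of the index $P$ replaces $B_P^G$ by $d^{-1/2}W^{1/2}e_xe_y^*W^{1/2}$. The block matrix is then bounded by a constant times the map $Y\mapsto d^{-1/2}(\operatorname{Tr}B_iY)_i$. With the Frobenius norm on $Y$, this map has norm $\|\Gamma\|^{1/2}$. The centering coefficients have squared $\ell^2$ norm $\operatorname{Tr}\varrho^2/d\le1/d$, which proves (3.29).

For the uniform measure we also have $\Phi_0=0$ and $\|\tilde\Phi\|\lesssim1/d$, since $N^{-2}\sum_PPYP^T=Y^T/N$. We may therefore perform the remaining steps with GUE increments. The final-scale conclusions of Subsection 3.5 then hold for $H_\circ+\sqrt\tau V$.

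**Proposition 3.7.** For $H_\circ+\sqrt\tau V$, the conclusion of Theorem 2.3 holds conditionally on $E$, uniformly in $E\in I$.

*Proof. Eigenvalues.* Let $y_j$ be the eigenvalues of $H_\circ$. By the Brézin–Hikami–Johansson formula [Joh01], the new eigenvalues are determinantal with kernel
$$
\frac{N}{\tau(2\pi i)^2}\int dw\oint dz\ \frac{e^{N[(w-v)^2-(z-u)^2]/2\tau}}{w-z}\prod_j\frac{w-y_j}{z-y_j}.
$$
Here $z$ encircles the $y_j$, and $w$ runs along a disjoint vertical line. The phase $f$ at $u=v=E$ satisfies $f'(z)=(z-E)/\tau-m_H(z)$. It has critical points $\omega=E+\tau m_H(\omega)$ and $\bar\omega$.

Move the vertical line through these points, and open the other contour into the two horizontal lines through them. After a conjugation of the kernel, the residue is
$$
\frac{\sin(N(u-v)\operatorname{Im}\omega/\tau)}{\pi(u-v)},\qquad\frac{\operatorname{Im}\omega}\tau=\pi\rho_{sc}(E)+o(1).
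$$
On the upper halves of the contours,
$$
\operatorname{Re}(f(w)-f(z))\le-c(|w-\omega|^2+|z-\omega|^2)/\tau.
$$
Above $I_0$ and at heights at least $2\eta$, this follows from $\tau|m_H'|=o(1)$. Lower on the vertical line, use that $\operatorname{Im}m_H(w)/\operatorname{Im}w$ decreases with the height. On the rest of the horizontal line, $\tau|m_H|$ is arbitrarily small if $I_0$ is chosen close enough to $[-2,2]$, because only a small fraction of the eigenvalues lies nearby.

For $u,v=E+O(1/N)$, the remaining double integral is thus $O(\sqrt{N/\tau})=o(N)$. This proves convergence to the sine process.

*Invariance of nearby eigenvectors.* Let $r\asymp d_*^2$ be even. Let $\mathbf U$ be the $N\times r$ matrix formed by the $r/2$ eigenvectors on each side of $E$. Their eigenvalues are within $O(r/N)$ of $E$.

Write $\sqrt\tau V=\sum_jV_j$ as the sum of its increments. Immediately after its own step, $V_j$ satisfies $q(V_j)\le K^C\sqrt\eta$, by (3.4) and $\|R\|\le K^C$. It is a deterministic observable for the later steps, so (3.6) preserves this bound.

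Apply (3.28) to each $V_j$ and use the eigenvalue equation. The traceless part of $\mathbf U^*H_\circ\mathbf U$ then has norm at most $(Kr)^C\sqrt{\eta/N}$.

Given the spectrum, the full eigenbasis has density proportional to
$$
\exp\Big(\frac N\tau\sum_\alpha\lambda_\alpha\langle u_\alpha,H_\circ u_\alpha\rangle\Big)
$$
with respect to Haar measure. Multiplying $\mathbf U$ on the right by any element of $U(r)$ changes the exponent by at most $(Kr)^Cd^{-1/2}=o(1)$. Up to $o(1)$ in total variation, we may therefore multiply $\mathbf U$ by an independent Haar matrix.

*Identification of the variance.* Let $A$ be one of the observables, normalized by $v_E(A,A)=1$, or a sum or difference of two such observables. The normalization costs at most $O(\sqrt n)$. Put
$$
M_{\alpha\beta}=\sqrt N\langle u_\alpha,A^\varrho u_\beta\rangle,\qquad p_\alpha=\frac{\operatorname{Im}(\lambda_\alpha-E-i\eta_*)^{-1}}{N\pi\rho_{sc}(E)} .
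$$
Take imaginary parts of both resolvents in (3.24), and use $|m(E+i0)|=1$ and $\operatorname{Re}m(E+i0)=-E/2$. Together with (3.26), this gives
$$
\sum_\alpha p_\alpha=1+o(1),\qquad\sum_\alpha p_\alpha M_{\alpha\alpha}=o(\sqrt{d_*}),\qquad\sum_{\alpha,\beta}p_\alpha p_\beta|M_{\alpha\beta}|^2=v_E(A,A)+o(1).
$$
These relations persist when the sums are restricted to our block. Indeed, by the local law and (3.28), the omitted parts are $O(d_*/r)$, $O(n^C)$ and $O(n^Cd_*/r)$ respectively.

Let $\mathring M$ be the traceless part of the block, and put $\nu=\|\mathring M\|_F/r$. The bound on $\|\hat A\|$ gives
$$
\|\mathring M\|\le K^Cr/\sqrt{d_*}=o(r),\qquad\nu=o(d_*).\tag{3.30}
$$
Under Haar conjugation, $\sum p_\alpha\mathring M_{\alpha\alpha}$ has variance $O(\nu^2/d_*)$. The scalar part of the block is therefore $o(\sqrt{d_*})$ in probability. Since $\sum p_\alpha^2\lesssim1/d_*$, this scalar part may be removed from the quadratic sum.

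The remaining sum $\sum p_\alpha p_\beta|\mathring M_{\alpha\beta}|^2$ has Haar mean $(1+o(1))\nu^2$ and second moment $O(\nu^4)$. It equals $v_E(A,A)+o(1)$ with probability tending to one. Hence $\nu^2=v_E(A,A)+o(1)$ in probability.

Polarization identifies the mixed traces of different observables. The same argument, starting from the local law, gives $N\|\mathbf U^*x\|^2=r(1+o(1))$.

*Gaussianity.* Any $p$ columns of the Haar matrix have the law of $\Xi(\Xi^*\Xi)^{-1/2}$, where $\Xi$ is an $r\times p$ standard complex Gaussian matrix. We have $\Xi^*\Xi/r\to\mathbb 1$. It thus suffices to consider the linear forms $\sqrt{N/r}\,x^*\mathbf U\Xi$ and the quadratic forms $\Xi^*\mathring M\Xi/r$.

By (3.30), any fixed real linear combination of the quadratic forms has operator norm $o(1)$, and its Frobenius norm is bounded. Diagonalize it and apply the central limit theorem. This gives joint normality with the stated covariance, and independence from the linear forms. The convergence is conditional on the spectrum, so the limit is also independent of the point process. ∎

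*Proof of Theorem 2.3.* Proposition A.1, applied to linear eigenvalue statistics, transfers the sine process from $H_\circ+\sqrt\tau V$ to $H_\circ+\sqrt\tau X$.

Next choose finitely many bump functions with short disjoint supports, equal to one on most of a long interval $[0,\ell]$. The sine process is simple. With probability arbitrarily close to one in both models, each of the first $p$ points is therefore alone in the support of some bump, at a point where that bump equals one.

On this event, the quantities in (A.1) give $|\psi_i|^2$, the products $\psi_i\mathcal O(A)_{ij}\bar\psi_j$ for $i\ne j$, and the differences $\mathcal O(A)_{ii}-\mathcal O(A)_{jj}$. These determine $\psi$ and $\mathcal O(A)$ continuously, up to the eigenvector phases, wherever all $\psi_i\ne0$. This holds almost surely in the limit. Since the phases are uniform, Propositions 3.7 and A.1 prove the theorem. ∎

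## Appendix A. Green's Function Comparison

Let $H_\circ,\eta,d,\tau$ be as in Subsection 3.6. Given a matrix $M$ and an energy $E$, we identify $f\in C_c^\infty(\mathbb R)$ with $f(N\rho_{sc}(E)(M-E))$. For observables normalized by $v_E(A,A)=1$, consider
$$
\begin{gathered}
\operatorname{Tr}f_1,\qquad N\langle x,f_1x\rangle,\qquad N^{3/2}\langle x,f_1Af_2x\rangle\quad(f_1f_2=0),\\
\sqrt N\big(\operatorname{Tr}f_1A\operatorname{Tr}f_2-\operatorname{Tr}f_2A\operatorname{Tr}f_1\big).
\end{gathered}\tag{A.1}
$$
These quantities do not change when a scalar is added to $A$.

**Proposition A.1.** Let $\Psi(M,E)$ be a bounded smooth function, with bounded derivatives, of finitely many quantities (A.1). If $\varphi$ is continuous and supported in the interior of $I_0$, then
$$
\int\varphi(E)\,\mathbb E\big[\Psi(H_\circ+\sqrt\tau X,E)-\Psi(H_\circ+\sqrt\tau V,E)\big]\,dE=o(1).
$$

*Proof.* Use the state $\varrho=\varrho_0(E)$ of Lemma 3.3. We first replace $X$ by $X^\varrho$. This amounts to the change of variables $E\mapsto E+\phi(E)$, where $\phi=\sqrt\tau\operatorname{Tr}\varrho X$ is exponentially small in $n$. We have
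$$
\partial_E\operatorname{Tr}\varrho A=\frac{\operatorname{Im}\big(\partial_E\omega_0\,\langle G(\omega_0)^2A^\varrho\rangle\big)}{\operatorname{Im}m_H(\omega_0)} .
$$
Therefore $\mathbb E|\phi'(E)|^2\lesssim\|\Gamma\|=o(1)$, and the integral changes by $o(1)$. The same applies to $V$.

Now fix $E$ and interpolate by
$$
M_u=H_\circ+\sqrt\tau\big(\sqrt u\,X^\varrho+\sqrt{1-u}\,V^\varrho\big),\qquad u\in[0,1].
$$
Write $Q^u(z)=\Lambda^{-1}(M_u-z)^{-1}\Lambda^{-1}$. By (3.29), Lemma 3.4 applies to the combined family of matrices, with $\omega=E+3iL\eta$. It bounds $Q^u$ by $K^C$ at a point of height comparable to $\eta$, within $O(\eta)$ of $E$. The resolvent identity then gives, for $|z-E|\lesssim1/N$,
$$
\|Q^u(z)\|+\|Q^u(z)-Q(\omega)\|_2\le K^C\eta/|\operatorname{Im}z| .
$$
Consequently $\|\Phi_0(Q^u(z))\|_2\le K^C(h+\kappa)\eta/|\operatorname{Im}z|$.

Express each $f_j$ by the Helffer–Sjöstrand formula, with an almost analytic extension of high order. The quantities (A.1) become polynomials of degree at most two in integrals of traces. Each trace has at most two factors $Q^u$, separated by $W/d$, $d^{-1/2}\hat A$ or $\Lambda xx^*\Lambda$. These separating matrices have Frobenius norm at most $n^C$.

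Let $\partial_YQ^u=-Q^uYQ^u$. Gaussian integration by parts gives
$$
\frac{d}{du}\mathbb E\Psi(M_u,E)=\frac{\tau}{2\eta}\,\mathbb E\sum_Pw_P\,\partial_{\hat P}^2\Psi .
$$
If both derivatives hit the same resolvent, the term contains $\Phi_0(Q^u)$. Every other term contains
$$
\operatorname{Tr}(Y\Phi_0(Y'))\qquad\text{or}\qquad\sum_Pw_P\operatorname{Tr}(Y\hat P)\operatorname{Tr}(Y'\hat P),
$$
where $Y$ and $Y'$ each contain a separating matrix. Both expressions are bounded by $\|\mathcal V\|_F\|Y\|_F\|Y'\|_F$.

On the exceptional event we use the trivial polynomial bounds on resolvents. The derivative is thus $O(d^C(h+\kappa))$ with an absolute exponent. This is $o(1)$ by (3.27). ∎

## Appendix B. The Examples

**Sparse Hamiltonians.** Here $\mu$ is the empirical measure of the $P_i$. Apart from $s(\mathbb 1)$, each $s(P)$ and $\tilde s(P)$ is an average of $M$ independent signs with mean $O(1/N)$. For $M\ge n^{2a+3}$, Hoeffding's inequality and a union bound give $\mathcal L=\{\mathbb 1\}$ and $\max\mu\le n^{-2a}$ with very high probability.

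**$k$-local Hamiltonians.** Let $P'\sim\mu$, and let $P$ act on $w$ qubits. Given the support of $P'$, the average commutation sign is $(-1/3)^j$, where $j$ is the size of the intersection of the supports. The weight $|P'|$ is at least $k/2$, except with probability $O(e^{-ck})$. Comparison with sampling with replacement [Hoe63] gives
$$
|s(P)|\le\mathbb E\Big(1-\frac{2w}{3n}\Big)^{|P'|}\le e^{-wk/3n}+O(e^{-ck}).
$$
Put $Y=(\sigma^y)^{\otimes n}$. Since $P'^T=(-1)^{|P'|}YP'Y$, the same bound holds for $\tilde s(P)$, with $w$ the weight of $PY$.

In the remaining case, $|\tilde s(Y)|=|\mathbb E(-1)^{|P'|}|\le1-ck/n$. This holds because the probabilities of the weights $j-1$ and $j$ have ratio $j/(3(n-j+1))$.

This proves the first condition, and gives $\log|\mathcal L|\lesssim an(\log n)^2/k$. On the other hand, with $k_1=\lfloor C\sqrt{n\log n}\rfloor$, we have $\max\mu\le\binom n{k_1}^{-1}\le n^{-k_1/3}$. The second condition follows for large $C$.

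**The SYK model.** Put $\ell=2n+2$ and use the Jordan–Wigner representation. On a parity sector, the even Majorana monomials $J\subset\{1,\dots,\ell\}$, taken modulo complementation, are the Pauli strings on $n$ qubits up to phases. For a uniform $q$-subset $J'$,
$$
s(J)=\mathbb E(-1)^{|J'\cap J|},\qquad\tilde s(J)=\pm\mathbb E(-1)^{|J'\cap(J\triangle J_0)|},
$$
where $J_0$ indexes the $n+1$ antisymmetric Majorana matrices. Since $n$ is even, $J\triangle J_0$ has odd size, so it is neither empty nor full.

For a set $S$ of size $w$, the proof of [FTW19, Lemma 5] shows that
$$
\big|\mathbb E(-1)^{|J'\cap S|}\big|\le\exp\Big(-\frac{\min(w,\ell-w)\min(q,\ell-q)}{2\ell}\Big).
$$
Both conditions now follow as in the previous example, using $\max\mu=\binom\ell q^{-1}$.
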